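\documentclass[leqno, 12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\addtocounter{section}{-1}

\newcommand{\on}{\operatorname}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Gen}{{\mathfrak G}}
\newcommand{\Uen}{{\mathfrak U}}
\newcommand{\MHS}{\on{MHS}}
\newcommand{\MHM}{\on{MHM}}
\newcommand{\MTS}{\on{MTS}}
\newcommand{\MTM}{\on{MTM}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\IC}{\on{IC}}
\newcommand{\rat}{\on{rat}}
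\newcommand{\pt}{\on{pt}}
\newcommand{\Ree}{\on{Re}}
\newcommand{\Imm}{\on{Im}}
\newcommand{\Proof}{\noindent {\sl Proof: }}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\numberwithin{equation}{section}

\title{The action of the Hodge group on perverse sheaves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction.}

Let $\MHS$ be the category of real mixed Hodge structures and $\Gen$ the
{\em Hodge group}, i.e., the group of tensor automorphisms of the functor
``underlying real vector space'' on $\MHS$. By Deligne \cite{D},
\be\label{hodge-group}
\Gen \,\simeq\, S\ltimes \Uen, \qquad S=R_{\CC/\RR}(\GG_m),
\ee
where $\Uen$ is pro-unipotent and its complexification is free on generators
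$z_{p,q}$, $p,q\geq 1$. Kapranov \cite{K} described $\MHS$ in terms of
$\CC^*$-equivariant connections on the plane, which makes $\Uen$ a completed
group of plane loops. We put $G=\Gen(\RR)$, considered as an abstract group,
and denote by $\chi: G\to\TT$ its projection to the circle $\TT=(S/\GG_m)(\RR)$.

The group $G$ acts on the cohomology of complex varieties, just as a Galois
group acts on $l$-adic cohomology. The Galois action, however, comes from an
action on the whole category of sheaves, and the sheaves with an arithmetic
structure are the equivariant ones. Goncharov (\cite{G}, Conjecture 1.2)
conjectured that Hodge theory has the same ``hidden symmetry'', with Saito's
mixed Hodge modules as the equivariant objects. The purpose of this paper is
to prove this conjecture.

\vskip .3cm

By a variety we mean a smooth quasi-projective variety over $\CC$. Let $\Pc(X)$
be the category of all algebraically constructible perverse sheaves of real
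vector spaces on a variety $X$. No condition is imposed on their monodromy.
By \cite{B}, the dg-category $D(X)=D^b(\Pc(X))$ is an enhancement of the
constructible derived category. Let $\MHM(X)$ be the category of algebraic real
mixed Hodge modules, and $\rat:\MHM(X)\to\Pc(X)$ the forgetful functor.

If $G$ acts on these categories compatibly with the standard functors, and $P$
is an equivariant object, then $G$ acts on the relative cohomology $H^i(U,Z;P)$
for any Zariski open $U\subset X$ and Zariski closed $Z\subset U$. We call $P$
{\em continuous} if all these representations are algebraic. This is the
counterpart of continuity of a Galois action. On a point, it singles out $\MHS$
among the representations of the abstract group $G$.

\begin{thm}\label{main}
The group $G$ acts by $\RR$-linear equivalences on the categories $\Pc(X)$, and
hence on the dg-categories $D(X)$, for all varieties $X$, in such a way that:

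(a) The functors $f^*, f_*, f^!, f_!, \otimes, \underline{\Hom}$ and Verdier
duality are equivariant. So are the isomorphisms $(f'f)^*\simeq f^*f'^*$ and
$f^*(K\otimes L)\simeq f^*K\otimes f^*L$. The action on $\Pc(\pt)$ is trivial.

(b) The functor $\rat$ lifts to an equivalence between $\MHM(X)$ and the
category of continuous $G$-equivariant objects of $\Pc(X)$.

(c) For $K,L\in D^b\MHM(X)$, the action of $G$ on $\Hom(\rat K,\rat L)$ is the
one defined by Saito's mixed Hodge structure on this space.

(d) Let $L$ be a semisimple complex local system whose local monodromies at
infinity have eigenvalues of modulus $1$ (no condition if $X$ is projective).
If $L$ corresponds to the Higgs bundle $(E,\theta)$, then $gL$ corresponds to
$(E,\chi(g)\theta)$.
\end{thm}

\begin{rems}
(a) In \cite{G} the variety is projective, and the conjecture is worded in terms
of the twistor group $\Gen_T=\GG_m\ltimes\Uen$, whose reductive part is meant to
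act through Simpson's non-algebraic action on Higgs fields \cite{S2}. Already on
a point, the representations of $\Gen_T$ are the mixed twistor structures, not
the Hodge structures (\cite{G}, Lemma 1.1). We therefore use the whole Hodge
group, as in the dictionary preceding the conjecture. It is an extension of
Simpson's circle by $\Gen_T$. As asked in \cite{G}, the action is constructed
without using Hodge modules, which appear afterwards as its fixed points. The
construction does use Mochizuki's theory of twistor $D$-modules.

\vskip .1cm

(b) Earlier results concern subcategories of $D(X)$. Goncharov \cite{G} used
Hodge correlators to construct an action on complexes with locally constant
cohomology on a projective variety. Pridham \cite{P} constructed Hodge and
twistor structures on relative Malcev homotopy types, allowing unitary monodromy
at infinity. Bakker, Brunebarbe and Tsimerman \cite{BBT} put twistor structures
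on deformations of local systems on open varieties. For sheaves of geometric
origin there is an action of the motivic Galois group, due to Ayoub \cite{A},
whose equivariant objects are the Nori motivic sheaves \cite{JT}; see
\cite{Dr}\cite{T} for related results on Hodge modules. Our construction gives
no explicit formulas, and apart from (d) we do not compare it with the one by
Hodge correlators.

\vskip .1cm

(c) The action is canonical on the perverse sheaves whose local monodromies have
eigenvalues of modulus $1$. This class contains all quasi-unipotent perverse
sheaves. The extension to the remaining sheaves uses the axiom of choice, in
particular a basis of $\CC$ over $\QQ$. I do not know whether a canonical
extension exists.

\vskip .1cm

(d) The action preserves supports. So, by embedding into a smooth variety, one
also gets an action satisfying (b) on a singular quasi-projective variety.
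\end{rems}

\vskip .2cm

The action is constructed in \S\ref{construction}. The main difficulty is the
following. A semisimple local system on an open stratum corresponds to a harmonic
bundle whose Higgs field has {\em purely imaginary} residues, and rotation of the
Higgs field destroys this property. For each $\QQ$-subspace $V\subset\CC$ we
define a category $\Kc_V$ of ``sheaves with residues in $V$''. The group $G$ acts
naturally on $\Kc_\CC$, while perverse sheaves form the subcategory $\Kc_{i\RR}$,
which is not invariant. We prove that $\Kc_V$ depends, up to equivalence, only on
the abstract $\QQ$-vector space $V$. Since $\CC\simeq i\RR$ over $\QQ$, the
category $\Kc_\CC$ is itself equivalent to that of perverse sheaves.

In \S\ref{equivariant} we prove the properties (a)--(d). We also show that the
same method produces symmetries of the six operations which apply an arbitrary
automorphism of the group $\RR_{>0}$ to the moduli of the monodromy eigenvalues.

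\numberwithin{equation}{subsection}

\section{Construction of the action.}\label{construction}

\subsection{Sheaf theories.}
Of all the operations, we keep track of only two, which are exact for the
perverse $t$-structure. The others will be recovered in Subsection \ref{six}.

A {\em theory} $\Ac$ consists of $\RR$-linear categories $\Ac(X)$, direct image
functors $i_*$ for closed embeddings, external products $\boxtimes$ and a unit
object ${\bf 1}\in\Ac(\pt)$, with the usual coherent isomorphisms. Formally, it is
a lax symmetric monoidal pseudofunctor on the category of varieties and closed
embeddings. Morphisms of theories, isomorphisms between morphisms, equivalences
and group actions are understood in the 2-category of such pseudofunctors. The
categories $\Pc(X)$ form a theory $\Pc$. In any theory, the tensor category
$\Ac(\pt)$ acts on $\Ac(X)$, and we write this action as $H\otimes M$.

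\begin{Defi}\label{realization}
Suppose that the $\Ac(X)$ are abelian categories of finite length, that $i_*$ and
$\boxtimes$ are exact, and that $\Ac(\pt)$ is Tannakian. A {\em realization} of
$\Ac$ is an exact faithful morphism $\rat:\Ac\to\Pc$ with the following property.
Let $\omega$ be the fiber functor on $\Ac(\pt)$ given by $\rat$. For any
$M,N\in\Ac(X)$ there are a complex $C\in D^b\Ac(\pt)$ and isomorphisms
$$
\Ext^i(M,H\otimes N)\simeq\Hom({\bf 1},H\otimes C[i]),\quad
\Ext^i(\rat M,\rat N)\simeq H^i(\omega C),\quad i=0,1,
$$
the first one natural in $H\in\Ac(\pt)$. Under these isomorphisms, the map
$\Ext^i(M,H\otimes N)\to\omega(H)\otimes\Ext^i(\rat M,\rat N)$ induced by $\rat$
is the one induced by $\omega$.
\end{Defi}

This property holds whenever the derived categories of $\Ac$ have six operations
compatible with $\rat$. One takes for $C$ the direct image of
$\underline\Hom(M,N)$ to the point, and uses the adjunctions.

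\vskip .2cm

We use the following results of Saito \cite{Sa1}. The categories $\MHM(X)$ form a
theory, $\MHM(\pt)=\MHS$, and the derived categories have six operations
compatible with $\rat$. Thus $\rat$ is a realization. It takes simple objects to
semisimple ones. The intersection complex of a polarizable real variation of
Hodge structure on a locally closed subvariety underlies a Hodge module.

As usual with real coefficients, the $V$-filtrations are indexed by $\RR$, so the
local monodromy need not be quasi-unipotent; see \cite{Sa2} and \cite{DV},
Appendix A. For the original convention of \cite{Sa1}, one adds the word
``quasi-unipotent'' to the perverse sheaves in Theorem \ref{main}(b). The proof
is the same.

\subsection{Reminder on twistor modules.}\label{reminder}
Let $Y$ be a connected variety and $\overline Y$ a smooth projective
compactification whose boundary $D=\bigcup D_i$ has simple normal crossings.
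A tame harmonic bundle $\Ec=(E,\theta,h)$ on $Y$ gives a family of flat connections
\be\label{family}
\nabla_h+\lambda^{-1}\theta+\lambda\theta^\dagger,\qquad\lambda\in\CC^*,
\ee
where $\nabla_h$ is the Chern connection. We denote by $L(\Ec)$ the local system
at $\lambda=1$. By the {\em residues} of $\Ec$ we mean the eigenvalues of the
residues of $\theta$ along the $D_i$. Blowing up the boundary adds only integer
combinations of them. So their $\QQ$-span does not depend on $\overline Y$, and
does not change when $Y$ is shrunk.

Let $\MTM(X)$ be the category of algebraic mixed twistor $D$-modules on $X$ with
real structure, whose pure constituents come from tame harmonic bundles. The next
theorem collects the results of Mochizuki which we need. For the pure case see
\cite{Sab}, \cite{M1} and \cite{M3}, Ch.~19. For the mixed case see \cite{M4}:
Chapter 13 treats real structures and the relation with Hodge modules, and
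Chapter 14 treats algebraic modules, restrictions on the KMS-spectrum, the
underlying perverse sheaves and the six operations.

\begin{thm}\label{mochizuki}
(a) The $\MTM(X)$ are abelian categories of finite length, and form a theory with
exact $i_*$ and $\boxtimes$. The category $\MTM(\pt)$ is the Tannakian category
$\MTS$ of real mixed twistor structures \cite{S3}, with fiber functor $\omega$
given by the fiber at $\lambda=1$.

(b) A tame harmonic bundle $\Ec$ on a locally closed subvariety $Y\subset X$
extends to a pure complex twistor module, of any prescribed weight, with strict
support the closure of $Y$. Let $T(\Ec)\in\MTM(X)$ be the sum of this module and
its conjugate. Every simple object is a summand of some $T(\Ec)$. For a
$\QQ$-subspace $V\subset\CC$, the Serre subcategories $\MTM_V(X)$ generated by
the $T(\Ec)$ with residues in $V$ form a subtheory.

(c) If $V\cap\RR=0$, then restriction to $\lambda=1$, followed by the de Rham
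functor, is a realization $\rat:\MTM_V\to\Pc$. It takes $T(\Ec)$ to the
intersection complex $\IC(L(\Ec))$, regarded as a real perverse sheaf.

(d) The Rees construction is an exact morphism of theories
$\Phi:\MHM\to\MTM_0$ commuting with $\rat$.
\end{thm}

Let us comment on (c). In Mochizuki's language, objects of $\MTM_V$ have
KMS-spectrum in $\RR\times V$. An element $(a,\alpha)$ of the spectrum contributes
the residue $\alpha-a-\overline\alpha$ to the connection at $\lambda=1$. The
condition $V\cap\RR=0$ says that this map is injective on $\RR\times V$, i.e.,
that the value $\lambda=1$ is generic. In particular, the residue is an integer
only for $(a,\alpha)\in\ZZ\times\{0\}$. This is why restriction to $\lambda=1$
commutes with unipotent nearby and vanishing cycles, and hence with $j_*$ and $j_!$
for open embeddings. Note also that the derived categories of \cite{M4} allow
irregular singularities. This does not affect $\Ext^0$ and $\Ext^1$, since the
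tame objects form a Serre subcategory.

\vskip .2cm

For $t\in\TT$ let $\rho_t$ be the inverse image under $\lambda\mapsto t^{-1}\lambda$.
The definitions of twistor modules, of real structures, and of $i_*$ and
$\boxtimes$ involve the $\lambda$-line only through its origin, its unit circle
and the involution $\lambda\mapsto-\lambda$. By transport of structure, the $\rho_t$
define an action of $\TT$ on the theory $\MTM$. By \eqref{family},
\be\label{rotation}
\rho_t\,T(E,\theta,h)\simeq T(E,t\theta,h),\qquad \rho_t\MTM_V=\MTM_{tV}.
\ee
Rees modules are graded, and their pairing and real structure are induced by data
independent of $\lambda$. So $\Phi$ lifts to a morphism into the theory of
$\TT$-equivariant objects. We denote by $c_t:\rho_t\Phi\to\Phi$ the resulting
isomorphisms. A Hodge structure of weight $0$ has trivial Rees bundle, and the
$c_t$ act on its fiber. We normalize $\chi$ so that $c_{\chi(g)}$ is the action
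of $g$ on such a structure.

\subsection{The theory $\Kc$ and its symmetries.}\label{theory-K}
Consider pairs $(t,\eta)$, where $t\in\TT$ and $\eta:\omega\to\omega\rho_t$ is an
isomorphism of fiber functors on $\MTS$. They form a group under
$(s,\xi)(t,\eta)=(st,\xi\rho_t\circ\eta)$.

\begin{lem}\label{pairs}
The map $(t,\eta)\mapsto g=\omega(c_t)\circ\eta\Phi$ identifies this group with
$G$, and $\chi(g)=t$.
\end{lem}

\Proof The formula defines a tensor automorphism of $\omega\Phi$, i.e., an element
of $G$. The cocycle condition for the $c_t$ makes the map a homomorphism, and
$\chi(g)=t$ by our normalization.

For $t=1$ we get the real points of the homomorphism
$\on{Aut}^\otimes(\omega)\to\Gen_T$ induced by $\Phi$, where $\Gen_T$ is the kernel
of $\Gen\to S/\GG_m$. This is an isomorphism (\cite{G}, Lemma 1.1). Indeed, both
groups are extensions of $\GG_m$ by a pro-unipotent group. Over $\CC$, the Rees
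bundles of the nontrivial extensions of the type $(0,0)$ by the types $(-p,-q)$,
with $p,q\geq 1$ and $p+q=n$, give the monomial \v Cech basis of
$H^1(\PP^1,{\mathcal O}(-n))$. So the map of unipotent radicals is bijective on
abelianizations, and its target $\Uen$ is free.

Finally, every $t$ occurs. The isomorphisms $\omega\to\omega\rho_t$ form a torsor
under $\GG_m\ltimes\Uen$, and such a torsor has a real point. \qed

\vskip .3cm

We now apply de-equivariantization \cite{AG}, as is done for sheaves of geometric
origin in \cite{A}\cite{JT}. Let $A\in\Ind(\MTS)$ be the commutative algebra
defined by
$$\Hom(H,A)=\omega(H)^*.$$
It is the regular representation of $\on{Aut}^\otimes(\omega)$, and has a counit
$\epsilon:\omega(A)\to\RR$.

\begin{Defi}
Let $\Kc_V(X)$ be the category of those $A$-modules in $\Ind\MTM(X)$ which are
quotients of $A\otimes M$ for some $M\in\MTM_V(X)$. With the external product taken
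over $A$, these categories form a theory $\Kc_V$. We put $\Kc=\Kc_\CC$.
\end{Defi}

An object $N$ of $\Kc(X)$ lies in $\Kc_V(X)$ if and only if its underlying
ind-object lies in $\Ind\MTM_V(X)$, as one sees by replacing $M$ with its image in
$N$. Hence $\Kc_V\cap\Kc_W=\Kc_{V\cap W}$. Further, $M$ has finite length, so $N$
lies in $\Kc_V(X)$ for some finite-dimensional $V$. Therefore there is a smallest
such $V$. We denote it by $V(N)$.

By Lemma \ref{pairs}, the group $G$ acts on the pair $(\MTM,\omega)$, and therefore
on the theory $\Kc$. Explicitly, if $g=(t,\eta)$, then $\eta$ gives an isomorphism
of algebras $\rho_tA\simeq A$, and $gN$ is $\rho_tN$ considered as an $A$-module via
this isomorphism. Thus
\be\label{action-K}
g(A\otimes M)\simeq A\otimes\rho_tM,\qquad g\,\Kc_V=\Kc_{tV},\qquad t=\chi(g).
\ee
By means of the $c_t$, the functor
\be\label{hodge-lift}
\MHM\lra\Kc_0,\qquad M\mapsto A\otimes\Phi(M),
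\ee
lifts to a morphism into the theory of $G$-equivariant objects.

On the point, $\Hom({\bf 1},-)$ identifies $\Kc(\pt)$ with the category of
finite-dimensional vector spaces, on which $G$ acts trivially. It takes
$A\otimes H$ to $\omega(H)$, and the isomorphism in \eqref{action-K} to $\eta$. By
Lemma \ref{pairs}, the functor \eqref{hodge-lift} therefore takes a mixed Hodge
structure to its underlying space with the tautological action of $G$.

\subsection{Harmonic bundles with residues in a given subspace.}
For $V=i\RR$ the next statement is the usual correspondence between semisimple
local systems and purely imaginary harmonic bundles \cite{M1}. We need it for
subspaces which are dense in $\CC$.

\begin{prop}\label{harmonic}
Let $V\subset\CC$ be a $\QQ$-subspace with $V\cap\RR=0$, and $L$ a complex local
system on $Y$. The following are equivalent:

(i) $L\simeq L(\Ec)$ for a tame harmonic bundle $\Ec$ with residues in $V$.

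(ii) $L$ is semisimple, and $\log|\mu|\in 4\pi\Imm(V)$ for every eigenvalue $\mu$
of its monodromy around any $D_i$.

In this case $\Ec$ is unique up to isomorphism.
\end{prop}

\Proof A tame harmonic metric defines $\RR$-indexed filtrations of $L$ near the
$D_i$, by the order of growth of flat sections. By Simpson's table
\cite{S1}\cite{M1}, a parabolic weight $a$ and a residue $\alpha$ of the Higgs
bundle correspond to
\be\label{table}
\text{filtration weight } 2\Ree\alpha,\qquad
\text{eigenvalue } \exp(2\pi i a+4\pi\Imm\alpha).
\ee
Since $\Imm$ is injective on $V$ and $\RR$ is divisible, there is a homomorphism of
abstract groups $b:\CC^*\to\RR$ such that
$$b\bigl(\exp(2\pi i a+4\pi\Imm\alpha)\bigr)=2\Ree\alpha,
\qquad a\in\RR,\ \alpha\in V.$$

Let $N_i$ be a small tubular neighborhood of $D_i$. The monodromy around $D_i$ is
an automorphism of $L|_{N_i-D}$. Let $L_{i,\mu}$ be its generalized eigenspaces.
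We filter $L|_{N_i-D}$ by giving $L_{i,\mu}$ the weight $b(\mu)$. Near each point of
$D$ these filtrations are simultaneously split by local subsystems, so they define
a regular filtered flat bundle $L_*$ in the sense of \cite{M2}. By \eqref{table}, a
tame harmonic metric on $L$ has residues in $V$ if and only if it is adapted to
$L_*$ and the eigenvalues satisfy the condition in (ii).

By the Kobayashi--Hitchin correspondence (\cite{M2}, Theorem 1.1), an adapted
pluriharmonic metric exists if and only if $L_*$ is polystable and its
characteristic numbers $\on{par-deg}$ and $\int\on{par-ch}_2$ vanish, for a fixed
ample class on $\overline Y$. The metric is then unique up to automorphisms. By
\cite{M2}, Proposition 1.7 and Remark 1.9, these numbers are obtained by intersecting
powers of the ample class with
$$
-\sum_{i,\mu}b(\mu)\,r_{i,\mu}\,[D_i]\qquad\text{and}\qquad
\frac12\sum_{i,\mu}b(\mu)\,\gamma_{i,\mu},
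$$
where
$$
\gamma_{i,\mu}\,=\,b(\mu)\,r_{i,\mu}\,[D_i]^2+
\sum_{j\neq i}\,\sum_{C}\,\sum_\nu b(\nu)\,r_{C,\mu,\nu}\,[C].
$$
Here $r_{i,\mu}$ is the rank of $L_{i,\mu}$, the index $C$ runs over the components
of $D_i\cap D_j$, and $r_{C,\mu,\nu}$ is the rank of $L_{i,\mu}\cap L_{j,\nu}$ near $C$.

Let $N\subset\overline Y$ be an open set in the classical topology and $L'$ a local
system on $N-D$. The homomorphism $b\circ\det$, applied to the monodromy of $L'$, is
a class in $H^1(N-D,\RR)$. By the Gysin sequence, the sum of the components of
$D\cap N$, with the residues of this class as coefficients, vanishes in $H^2(N,\RR)$.
Note that this does not require $b$ to be continuous. We use it twice.

First, take $N=N_i$ and $L'=L_{i,\mu}$. Restricting the relation to $D_i$ and
pushing it forward to $\overline Y$, we get $\gamma_{i,\mu}=0$. So the second
characteristic number vanishes.

Second, take $N=\overline Y$ and let $L'$ be any local subsystem of $L$. The
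filtrations induced on $L'$ are given by the same rule, so $L'$ has parabolic degree
$0$. Hence $L_*$ has degree $0$, and it is stable if and only if $L$ is irreducible.
Our filtrations are compatible with direct sums, so $L_*$ is polystable if and only
if $L$ is semisimple. \qed

\subsection{Comparison with perverse sheaves.}
We start with a general lemma. Arguments of this type, by universal extensions, are
well known for local systems and for sheaves of geometric origin, cf.\
\cite{DE}\cite{A}\cite{T}.

\begin{lem}\label{descent}
Let $\Ac$ be a theory with a realization, and suppose that $\rat$ takes simple
objects to semisimple ones. Let $\Bc\subset\Pc(X)$ be the Serre subcategory generated
by $\rat\Ac(X)$, and $A\in\Ind\Ac(\pt)$ the regular representation. Then:

(a) Every object of $\Bc$ is a quotient of $\rat M$ for some $M\in\Ac(X)$.

(b) The functor $r(N)=\rat(N)\otimes_{\omega(A),\epsilon}\RR$ is an equivalence from
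the category of $A$-modules in $\Ind\Ac(X)$ to $\Ind\Bc$. The quotients of the modules
$A\otimes M$, $M\in\Ac(X)$, correspond to the objects of $\Bc$.
\end{lem}

\Proof Write $A$ as the union of its finite-dimensional subobjects $A_k$. For
$H\in\Ac(\pt)$ the representation $A\otimes H$ is injective, and $\epsilon$ identifies
its invariants with $\omega(H)$. Applying this to the cohomology objects of the complex
$C$ from Definition \ref{realization}, we find that $\rat$ and $\epsilon$ induce
isomorphisms
\be\label{ext}
\varinjlim_k\,\Ext^i(M,A_k\otimes N)\,\buildrel\sim\over\lra\,
\Ext^i(\rat M,\rat N),\qquad i=0,1.
\ee

Consider the following property of $P\in\Bc$: for every $M$, every class in
$\Ext^1(\rat M,P)$ vanishes on $\rat M'$ for some epimorphism $M'\to M$. It holds for
$P=\rat N$. Indeed, by \eqref{ext} the class comes from an extension $M'$ of $M$ by
$A_k\otimes N$, and this extension splits when pulled back to $M'$. The property passes
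to direct summands and to extensions. By the semisimplicity assumption, every simple
object of $\Bc$ is a summand of some $\rat N$. So the property holds for all $P$. This
implies:

\vskip .2cm

$(*)$ Given an epimorphism $P'\to P$ in $\Bc$ and a morphism $\rat M\to P$, there is an
epimorphism $M'\to M$ such that $\rat M'\to P$ lifts to $P'$.

\vskip .2cm

Part (a) follows from $(*)$ by induction on the length. Further, $(*)$ remains true in
$\Ind\Bc$, because $P'\times_P\rat M$ has a subobject of finite length which maps onto
$\rat M$.

Let $R:\Ind\Bc\to\Ind\Ac(X)$ be the right adjoint of $\rat$. It commutes with filtered
colimits, since $\rat$ preserves compact objects. It is exact by $(*)$, and by (a) it
kills no nonzero object. The map $\omega(A)\otimes\rat R(P)\to P$, given by $\epsilon$
and the counit of the adjunction, makes $R(P)$ into an $A$-module. With this structure
$R$ is right adjoint to $r$.

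By \eqref{ext} for $i=0$, the unit $N\to Rr(N)$ is an isomorphism for the free modules
$N=A\otimes M$. Both functors commute with colimits, and every module is a colimit of
free ones, so the unit is always an isomorphism. Since $R$ is conservative, the counit
is an isomorphism too. The last claim follows from (a), as $r(A\otimes M)=\rat M$. \qed

\vskip .3cm

For a $\QQ$-subspace $I\subset\RR$, let $\Pc_I(X)\subset\Pc(X)$ be the Serre subcategory
generated by the sheaves $\IC(L)$, where $L$ is an irreducible complex local system on
a locally closed subvariety, all of whose local monodromy eigenvalues satisfy
$\log|\mu|\in4\pi I$. Thus $\Pc_\RR=\Pc$.

\begin{thm}\label{comparison}
If $V\cap\RR=0$, then we have an equivalence of theories
$$r:\Kc_V\lra\Pc_{\Imm(V)}.$$
For $W\subset V$, its restriction to $\Kc_W$ is the equivalence corresponding to $W$.
\end{thm}

\Proof By Theorem \ref{mochizuki}(b,c) and Proposition \ref{harmonic}, the theory
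$\MTM_V$ satisfies the assumptions of Lemma \ref{descent}, with
$\Bc=\Pc_{\Imm(V)}(X)$. The functor $r$ is the composite of $\rat$ with an extension of
scalars, so it is a morphism of theories. Its definition does not involve $V$. \qed

\begin{rem}
The subgroup $\Gen_T(\RR)=\on{Ker}\chi$ preserves $\Kc_{i\RR}\simeq\Pc$. So this subgroup
has an action on all perverse sheaves which involves no choices.
\end{rem}

\subsection{Moving the residues.}\label{moving}
Combining Theorem \ref{comparison} with rotations, we can slide a subspace of $\CC$
along any direction transversal to it.

\begin{lem}\label{slide}
Let $\ell\subset\CC$ be a real line through $0$. Let $V,V'$ be $\QQ$-subspaces such that
$V\cap\ell=V'\cap\ell=0$ and $V+\ell=V'+\ell$, and let $\pi:V\to V'$ be the projection
along $\ell$. Then there is an equivalence of theories $m:\Kc_V\to\Kc_{V'}$ which induces
an equivalence $\Kc_W\to\Kc_{\pi(W)}$ for each $W\subset V$, and whose restriction to
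$\Kc_{V\cap V'}$ is isomorphic to the identity.
\end{lem}

\Proof Choose $g\in G$ such that $t=\chi(g)$ takes $\ell$ to $\RR$. For any $W$ with
$W\cap\ell=0$, the functor $r\circ g$ is an equivalence $\Kc_W\to\Pc_{\Imm(tW)}$, by
\eqref{action-K} and Theorem \ref{comparison}. These equivalences are compatible with
inclusions, and $\Imm(tW)$ depends only on $W+\ell$. So we can put
$$m=(r\circ g|_{\Kc_{V'}})^{-1}\circ(r\circ g|_{\Kc_V}).\qed$$

The lemma does not apply to $V=\CC$, which has no transversal direction. We get around
this by moving the vectors of a basis one at a time, each in its own direction. Any
given object is affected by only finitely many of these moves.

\begin{thm}\label{independence}
For any isomorphism $\pi:V\to V'$ between $\QQ$-subspaces of $\CC$ there is an
equivalence of theories $F:\Kc_V\to\Kc_{V'}$ whose restriction to $\Kc_0$ is isomorphic
to the identity.
\end{thm}

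\Proof Choose a basis $(e_\beta)$ of $V$, indexed by the ordinals $\beta$ smaller than the
cardinal $\dim_\QQ V$. We choose complex numbers $y_\beta$ by transfinite induction. Let
$k_\beta\subset\RR$ be the field generated by the real and imaginary parts of
$$e_\gamma,\ \pi(e_\gamma)\quad(\gamma\leq\beta),\qquad y_\gamma\quad(\gamma<\beta).$$
Its cardinality is less than that of $\RR$. So we can take $y_\beta$ with $\Ree y_\beta$ and
$\Imm y_\beta$ algebraically independent over $k_\beta$. The $y_\beta$ are linearly
independent over $\QQ$. Let $V''$ be their span. It is enough to construct an equivalence
$\Kc_V\to\Kc_{V''}$ which is the identity on $\Kc_0$, since the same construction applies
to $V'$ with the basis $(\pi(e_\beta))$.

Put $d_\beta=y_\beta-e_\beta$. We claim that for each $\beta$ the real numbers
\be\label{independent}
\Imm(\overline d_\beta\, e_\gamma)\quad(\gamma\leq\beta),\qquad
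\Imm(\overline d_\beta\, y_\gamma)\quad(\gamma>\beta)
\ee
are linearly independent over $\QQ$. Suppose that a nontrivial relation involves some
$\gamma>\beta$, and take the largest one. Since $d_\beta\neq0$, we get a nontrivial affine
relation between $\Ree y_\gamma$ and $\Imm y_\gamma$ over $k_\gamma$, which is impossible.
Otherwise the relation has the form $\Imm(\overline d_\beta v)=0$, where $v\neq0$ has real
and imaginary parts in $k_\beta$. This contradicts the choice of $y_\beta$.

Denoting $\QQ$-spans by angle brackets, put
$$
V_\beta^-=\langle e_\gamma\ (\gamma\leq\beta),\ y_\gamma\ (\gamma>\beta)\rangle,\qquad
V_\beta^+=\langle e_\gamma\ (\gamma<\beta),\ y_\gamma\ (\gamma\geq\beta)\rangle.
$$
We have $e_\beta\equiv y_\beta$ modulo $\ell=\RR d_\beta$. So the independence of
\eqref{independent} shows that $V_\beta^-$, $V_\beta^+$ and $\ell$ satisfy the assumptions
of Lemma \ref{slide}. The projection along $\ell$ takes $e_\beta$ to $y_\beta$ and fixes the
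other generators. We obtain an equivalence $m_\beta:\Kc_{V_\beta^-}\to\Kc_{V_\beta^+}$, and
we fix an isomorphism $u_\beta$ between its restriction to $\Kc_{V_\beta^-\cap V_\beta^+}$
and the identity.

For a finite set of indices $B=\{\beta_1<\dots<\beta_n\}$, let $V_B$ and $V''_B$ be the
spans of the corresponding $e_\beta$ and $y_\beta$. Consider
\be\label{FB}
F_B=m_{\beta_1}\circ\dots\circ m_{\beta_n}:\ \Kc_{V_B}\lra\Kc_{V''_B}.
\ee
This is well defined and is an equivalence. Indeed, the largest index is moved first, so
$m_{\beta_k}$ is applied to the subtheory corresponding to
$$\langle e_{\beta_1},\dots,e_{\beta_k},y_{\beta_{k+1}},\dots,y_{\beta_n}\rangle
\subset V^-_{\beta_k}.$$

Now restrict $F_B$ to $\Kc_{V_{B'}}$, where $B'\subset B$. For $\beta\in B-B'$ the factor
$m_\beta$ is then applied to a subtheory of $\Kc_{V_\beta^-\cap V_\beta^+}$. So the
$u_\beta$, $\beta\in B-B'$, give an isomorphism of this restriction with $F_{B'}$. These
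isomorphisms are transitive for $B''\subset B'\subset B$, because different $u_\beta$ act on
different factors of \eqref{FB}. The theories $\Kc_V$ and $\Kc_{V''}$ are the directed unions
of the $\Kc_{V_B}$ and of the $\Kc_{V''_B}$. Therefore the $F_B$ glue to an equivalence. Its
restriction to $\Kc_0$ is $F_\emptyset$, which is the identity. \qed

\vskip .3cm

We can now define the action. Choose a $\QQ$-linear isomorphism $\CC\to i\RR$. Theorems
\ref{independence} and \ref{comparison} give an equivalence of theories
\be\label{Theta}
\Theta:\ \Kc\buildrel F\over\lra\Kc_{i\RR}\buildrel r\over\lra\Pc,
\qquad \Theta|_{\Kc_0}\simeq r.
\ee
We let $G$ act on the theory $\Pc$ by transporting its action on $\Kc$ along $\Theta$. On the
invariant subtheory $\Pc_0=r(\Kc_0)$ this action does not depend on any choices.

\section{Hodge modules as equivariant sheaves.}\label{equivariant}

\subsection{The six operations. Proof of Theorem \ref{main}(a).}\label{six}
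The composite of \eqref{hodge-lift} with $\Theta$ is $\rat$. So we have a morphism of theories
\be\label{lift}
e:\MHM\lra\Pc^G
\ee
into the theory of equivariant objects, which lifts $\rat$. It is exact, so it extends to
complexes. We saw in Subsection \ref{theory-K} that the action on $\Pc(\pt)$ is trivial. The
rest of part (a) is a case of the following.

\begin{prop}\label{operations}
Let a group act on the theory $\Pc$, and suppose that $\rat:\MHM\to\Pc$ lifts to a morphism
into the theory of equivariant objects. Then the functors and isomorphisms listed in Theorem
\ref{main}(a) are equivariant.
\end{prop}

\Proof The functors $i_*$ and $\boxtimes$ are exact, so they induce equivariant functors on the
dg-categories $D(X)$. Under the equivalence of \cite{B} these are the usual direct image and
external product. The constant sheaves $\RR_X$ are equivariant objects. The morphisms
$\RR_X\boxtimes\RR_Y\simeq\RR_{X\times Y}$ and $\RR_Y\to i_*\RR_X$, for a closed embedding
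$i:X\to Y$, are equivariant, since they come from $D^b\MHM$.

The group acts by equivalences. So an adjoint of an equivariant functor is equivariant, in the
unique way for which the unit and the counit are equivariant. Thus $i^*$ is equivariant for
closed embeddings. By adjunction, so are the isomorphisms
$$
(i'i)^*\simeq i^*i'^*,\qquad (i\times i')^*(K\boxtimes L)\simeq i^*K\boxtimes i'^*L,
\qquad i^*\RR_Y\simeq\RR_X.
$$
For an arbitrary $f:X\to Y$, with graph $\gamma_f:X\to X\times Y$, we make $f^*$ equivariant by
the formula $f^*K=\gamma_f^*(\RR_X\boxtimes K)$. Given $f':Y\to Z$, we have
$(1\times\gamma_{f'})\gamma_f=(1,f,f'f)=(\gamma_f\times1)\gamma_{f'f}$. So the composition
isomorphism factors as
$$
\begin{aligned}
f^*f'^*K&=\gamma_f^*\bigl(\RR_X\boxtimes\gamma_{f'}^*(\RR_Y\boxtimes K)\bigr)
\simeq(1,f,f'f)^*(\RR_{X\times Y}\boxtimes K)\\
&\simeq\gamma_{f'f}^*(\gamma_f^*\RR_{X\times Y}\boxtimes K)\simeq(f'f)^*K,
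\end{aligned}
$$
and each step is equivariant. In the same way, inverse images commute equivariantly with
$\boxtimes$. It follows that $K\otimes L=\Delta^*(K\boxtimes L)$ is equivariant, together with
its compatibility with $f^*$.

The functors $f_*$ and $\underline\Hom$ are right adjoint to $f^*$ and $\otimes$. Verdier duality
on a variety of dimension $n$ is ${\mathbb D}=\underline\Hom(-,\RR_X(n)[2n])$, where the dualizing
complex is equivariant by \eqref{lift}. Finally, $f_!={\mathbb D}f_*{\mathbb D}$ and
$f^!={\mathbb D}f^*{\mathbb D}$. \qed

\subsection{Proof of Theorem \ref{main}(c) and (d).}\label{cd}
Let $K,L\in D^b\MHM(X)$, let $C$ be the direct image of $\underline\Hom(K,L)$ to the point, and put
$H=H^0(C)$. This is Saito's mixed Hodge structure on $\Hom(\rat K,\rat L)$. The category $\MHS$ has
cohomological dimension $1$, so $C$ is the sum of its cohomology objects. By adjunction we get a
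morphism $H\otimes K\to L$ which lifts the evaluation map. Applying $e$, we see that the evaluation
map is equivariant for the tautological action of $G$ on $H$. This is part (c).

If $K,L\in\MHM(X)$, then $C$ has no cohomology in negative degrees, so $\Hom(K,L)=\Hom(\RR(0),H)$.
As $G$ is Zariski dense in $\Gen$, this space is $H^G$. Thus {\em the functor $e$ is fully faithful}.

\vskip .2cm

A complex perverse sheaf is an object of $\Pc(X)$ with an action of $\CC$, so $G$ acts on complex
perverse sheaves as well. The objects $T(\Ec)$ carry an action of $\CC$ respected by $\rho_t$.
If $\Ec=(E,\theta,h)$ has zero residues, then \eqref{rotation}, \eqref{action-K} and \eqref{Theta}
give an isomorphism of complex perverse sheaves
\be\label{simpson}
g\,\IC\bigl(L(E,\theta,h)\bigr)\,\simeq\,\IC\bigl(L(E,\chi(g)\theta,h)\bigr).
\ee
Together with Proposition \ref{harmonic} for $V=0$, this proves part (d).

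\subsection{Relative cohomology.}
For $K\in D(X)$ and an open $U\subset X$, let $K_U$ be the extension by zero of $K|_U$. The morphism
$K_U\to K$ is determined, up to a unique isomorphism, by two conditions: it is bijective on the
stalks over $U$, and the other stalks of $K_U$ vanish. The action of $G$ commutes with taking stalks.
So an equivariant structure on $K$ induces a unique one on $K_U$ for which $K_U\to K$ is equivariant.
This gives the action of $G$ on
$$H^i(U,Z;P)=\Hom\bigl((\RR_X)_U,\,P_{U-Z}[i]\bigr)$$
used in the definition of continuity.

If $P=e(M)$, then, by uniqueness, the equivariant structures on both arguments come from complexes
of Hodge modules. By Theorem \ref{main}(c), {\em the object $e(M)$ is continuous}.

\begin{lem}\label{faithful}
For any nonzero morphism $\phi:P\to P'$ in $\Pc(X)$ there is a pair $(U,Z)$ such that $\phi$ induces
a nonzero map on $H^0(U,Z;-)$.
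\end{lem}

\Proof Choose an affine open $U$ on which $\phi\neq0$, and embed it in a projective space. Let $Z$ be
the section of $U$ by a general hypersurface of degree $m$. By Artin's vanishing theorem and
Beilinson's form of the Lefschetz theorem (\cite{B}, Lemma 3.3; \cite{dCM}, \S5), we have
$H^i(U,Z;Q)=0$ for $i\neq0$ and for each of the finitely many simple constituents $Q$ of $P|_U$ and
$P'|_U$. So $H^0(U,Z;-)$ is exact on the Serre subcategory which they generate. It remains to show
that $H^0(U,Z;Q)\neq0$ for $m\gg0$, where $Q$ is now the image of $\phi|_U$.

Choose a stratification of the support of $Q$ by smooth connected strata $\Sigma$ adapted to $Q$. Let
$q_\Sigma$ be the Euler characteristic of the stalk of $Q$ on $\Sigma$, and denote by $\on{eu}$ the
Euler characteristic of a space. Then
$$\dim H^0(U,Z;Q)=\sum_\Sigma q_\Sigma\cdot\on{eu}(\Sigma-Z).$$
If $\dim\Sigma=d$, then $\on{eu}(\Sigma-Z)$ is a polynomial in $m$ with leading term
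$(-1)^d\deg(\overline\Sigma)\,m^d$. To see this, take a normal crossing compactification of $\Sigma$
mapping to $\overline\Sigma$. The hypersurface is transversal to all its closed strata $Y$, and
$\on{eu}(Y-Z)=\int_Yc(T_Y)/(1+m\xi)$, where $\xi$ is the hyperplane class. Our claim follows by
inclusion and exclusion.

On the strata of maximal dimension $d$, the perverse sheaf $Q$ is a nonzero local system placed in
degree $-d$, so $(-1)^dq_\Sigma>0$. Hence the sum is positive for $m\gg0$. \qed

\subsection{Proof of Theorem \ref{main}(b).}
We know that $e$ is fully faithful and takes values in continuous objects. To prove essential
surjectivity we first look at the simple constituents.

\begin{lem}\label{constituents}
Let $P\in\Pc(X)$ be such that $gP\simeq P$ for all $g\in G$. Then $P$ lies in the Serre subcategory
generated by $\rat\MHM(X)$.
\end{lem}

\Proof The group $G$ permutes the finitely many isomorphism classes of simple constituents of
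$P\otimes\CC$. By \eqref{hodge-group} it is generated by the divisible groups $\CC^*$ and $\Uen(\RR)$,
so it has no nontrivial finite quotients. Thus $gQ\simeq Q$ for every constituent $Q$ and every $g$.

By \eqref{action-K}, the subspace $V(\Theta^{-1}Q)\subset\CC$ is invariant under $\TT$. It is
finite-dimensional over $\QQ$, hence countable, and so it is zero. Therefore $Q$ lies in $\Pc_0(X)$.
By Proposition \ref{harmonic}, $Q=\IC(L)$, where $L=L(E,\theta,h)$ for a tame harmonic bundle with zero
residues.

Let $t\in\TT$ be of infinite order. By \eqref{simpson} and the uniqueness in Proposition \ref{harmonic},
there is an isomorphism $u:(E,\theta,h)\to(E,t\theta,h)$. We now use Simpson's argument (\cite{S2},
Lemma 4.1). Being holomorphic and unitary, $u$ is parallel for the Chern connection. So its eigenvalues
are constant, and its eigenbundles $E_s$ are holomorphic and mutually orthogonal. The Higgs field takes
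$E_s$ to $E_{ts}\otimes\Omega^1$. As $t$ has infinite order, the eigenvalues fall into finite strings
$s,ts,t^2s,\dots$, and we get an orthogonal $\ZZ$-grading of $E$ for which $\theta$ has degree $-1$.
This makes $L$ a polarizable complex variation of Hodge structure.

The real local system underlying $L$ is then a polarizable real variation, with complexification
$L\oplus\overline L$. So $Q$, regarded as a real perverse sheaf, underlies a Hodge module. Since
$P\otimes\CC$, regarded as a real perverse sheaf, is $P\oplus P$, the lemma follows. \qed

\vskip .3cm

Let now $P$ be a continuous equivariant perverse sheaf. By Lemma \ref{constituents} and Lemma
\ref{descent}(a) for the theory $\MHM$, there are a Hodge module $M$ and an epimorphism $\rat M\to P$,
not necessarily equivariant. Consider the finite-dimensional representation
$$H=\Hom_{\Pc(X)}(\rat M,P)$$
of $G$. By Lemma \ref{faithful}, it embeds equivariantly into a finite sum of spaces
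$$\Hom\bigl(H^0(U,Z;\rat M),\,H^0(U,Z;P)\bigr).$$
These are algebraic representations, as $e(M)$ and $P$ are continuous. By Zariski density of $G$, the
subrepresentation $H$ is algebraic too, i.e., it is a mixed Hodge structure. The evaluation map
$$e(H\otimes M)\lra P$$
is an equivariant epimorphism. Let $P'$ be its kernel.

By Lemma \ref{descent}(a) again, there is an epimorphism $\rat M'\to P'$. The representation
$H'=\Hom(\rat M',P')$ is contained in $\Hom(\rat M',\rat(H\otimes M))$, so it is algebraic by Theorem
\ref{main}(c). We obtain an exact sequence of equivariant objects
$$e(H'\otimes M')\lra e(H\otimes M)\lra P\lra0.$$
Since $e$ is fully faithful, the first arrow comes from a morphism of Hodge modules. Since $e$ is exact,
it takes the cokernel of this morphism to $P$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Symmetries which change the monodromy eigenvalues.}
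Automorphisms of the field $\CC$ act on complex constructible sheaves, but only semilinearly. The
construction of Subsection \ref{moving} gives linear symmetries, whose effect on the eigenvalues
need not respect addition.

\begin{thm}
Let $\varphi$ be an automorphism of the abstract group $\CC^*$ which is the identity on the unit circle
and preserves $\RR_{>0}$. There is an $\RR$-linear autoequivalence $F$ of the theory $\Pc$ such that:

(a) $F$ is isomorphic to the identity on $\Pc_0$ and commutes with the six operations.

(b) If $L$ is a local system on a curve, then the Jordan form of the monodromy of $F(L)$ at each puncture
is obtained from that of $L$ by applying $\varphi$ to the eigenvalues.
\end{thm}

\Proof Define a $\QQ$-linear automorphism $\pi$ of $i\RR$ by
$\varphi(e^{4\pi\Imm\alpha})=e^{4\pi\Imm\pi(\alpha)}$. Let $F$ be the autoequivalence of
$\Kc_{i\RR}\simeq\Pc$ constructed from it in Theorem \ref{independence}. Part (a) follows from
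Proposition \ref{operations} for the action of $\ZZ$ generated by $F$.

For $\alpha\in\CC$ let $T_\alpha\in\MTM(\GG_m)$ correspond, in a fixed weight, to the trivial Hermitian
line bundle with Higgs field $\alpha\,dx/x$. Then $\rho_tT_\alpha\simeq T_{t\alpha}$, and the local system
at $\lambda=1$ has monodromy $e^{4\pi\Imm\alpha}$. So each equivalence of Lemma \ref{slide} takes
$A\otimes T_\alpha$ to $A\otimes T_{\alpha'}$, where $\alpha'$ is the projection of $\alpha$: both have the
same image under $r\circ g$. By \eqref{FB}, it follows that $F$ takes the rank one local system on $\GG_m$
with monodromy $\mu>0$ to the one with monodromy $\varphi(\mu)$. Every indecomposable real local system on
$\GG_m$ is the tensor product of such a system with one whose eigenvalues have modulus $1$, and $F$ fixes
the latter. This proves (b) for $\GG_m$.

In general, $F$ preserves local systems, as they are the dualizable objects with stalks in degree $0$. Let
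$x$ be a puncture of the curve. After shrinking the curve, a local parameter at $x$ gives a map $z$ to
$\GG_m$. Let $j$ be the embedding which fills in $x$. The Jordan form of the monodromy of $L$ at $x$ is
determined by the dimensions of the spaces
$$H^0\bigl(j_*\underline\Hom(z^*J,L)\bigr)_x,$$
where $J$ runs over the local systems on $\GG_m$. By (a), these dimensions do not change when $(J,L)$ is
replaced by $(F(J),F(L))$. So (b) follows from the case of $\GG_m$. \qed

\end{document}
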